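# Langmuir collapse for the vector Zakharov system and the sharp radial blow-up rate in all dimensions d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove finite-time collapse from smooth data for Zakharov's vector equations in three dimensions, and for the scalar and vector systems in every dimension $d\ge3$. For every mass and every energy we construct a thin spherical shell that carries the whole mass into the origin, arriving at $1/\sqrt5$ times the sound speed, with $\|\nabla E(t)\|_{L^2}\simeq (T-t)^{-(d-1)}$. In a time-averaged sense, no spherically symmetric solution blows up faster. We also prove that every smooth spherically symmetric solution of negative energy blows up in finite time.

## 1. Introduction

Zakharov's equations for Langmuir waves [22, 3] are
$$iE_t+\nabla(\nabla\cdot E)-\alpha\nabla\times\nabla\times E=nE,\qquad n_t+\nabla\cdot v=0,\qquad v_t+\nabla(n+|E|^2)=0.\tag{1.1}$$
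Here $E:\mathbb R^{1+3}\to\mathbb C^3$ and $\alpha$ is large. In the electrostatic limit, $E=\nabla\phi$ and the first equation becomes $\Delta(i\phi_t+\Delta\phi)=\nabla\cdot(n\nabla\phi)$. Zakharov predicted in 1972 that solutions collapse in finite time.

We study
$$iE_t+\Delta E=nE,\qquad n_t+\nabla\cdot v=0,\qquad v_t+\nabla(n+|E|^2)=0\qquad\text{on }\mathbb R^d,\tag{Z}$$
with $E\in\mathbb C$ (the *scalar case*) or $E\in\mathbb C^d$ (the *vector case*). Put $r=|x|$, and let $\mathbf e=1$ or $\mathbf e=x/r$ respectively. A triple is *symmetric* if $E=E(r)\mathbf e$, $n=n(r)$ and $v=v(r)x/r$.

A symmetric vector field is a gradient. Hence **a symmetric vector solution of (Z) in $\mathbb R^3$ solves (1.1) for every $\alpha$, and it solves the electrostatic system.**

A *smooth* solution is $C^\infty$ in time with values in $H^\infty=\bigcap_sH^s$. It conserves the mass and the energy
$$M=\|E\|_2^2,\qquad \mathcal E=\int|\nabla E|^2+n|E|^2+\tfrac12n^2+\tfrac12|v|^2 .$$

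### Previous results

The following results all concern the scalar model.

- For $d=2$, Glangetas and Merle [6] constructed self-similar blow-up solutions.
- For $d=2,3$, Merle [14] proved that radial solutions of negative energy blow up in finite or infinite time. Liu [12] recently excluded infinite time.
- For $d=3$, Yin [21] recently constructed smooth supersonic collapse at the length scale $(T-t)^{2/3}$.
- For $d=4$, Krieger and Schmid [11] constructed blow-up by concentration of the ground state, at finite Sobolev regularity and under a spectral assumption.

The survey [3, §2.1] lists even the extension of Merle's theorem to the vector system as open. To our knowledge, no finite-time blow-up solution was known for (1.1) with $\alpha\neq1$, for its electrostatic limit, or for (Z) with $d\ge5$.

### New results

**Theorem 1.** *Let $d\ge3$, $M>0$ and $\mathcal E_0\in\mathbb R$. In both the scalar and the vector case, (Z) has a smooth symmetric solution on a finite interval $[0,T)$, with mass $M$ and energy $\mathcal E_0$, which behaves as follows as $t\uparrow T$. There are functions*
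$$R(t)\sim\frac{T-t}{\sqrt5},\qquad \lambda(t)\sim\frac{16\,|\mathbb S^{d-1}|}{5M}\,R(t)^{d-1}$$
*such that, uniformly on $\mathbb R^d$,*
$$\lambda|E|=\sqrt{8/5}\,\operatorname{sech}\frac{r-R}{\lambda}+o(1),\qquad \lambda^2n=-2\operatorname{sech}^2\frac{r-R}{\lambda}+o(1).$$
*Moreover $\|\nabla E(t)\|_2\sim\sqrt{M/3}\,\lambda(t)^{-1}$ and $|E(t)|^2dx\rightharpoonup M\delta_0$.*

**Theorem 2.** *Let $d\ge3$. Consider a smooth symmetric solution of (Z), scalar or vector, with maximal forward lifespan $[0,T)$.*

*(a) If $\mathcal E<0$, then $T<\infty$.*

*(b) If $T<\infty$, there is $C$ such that for all $t<T$,*
$$\int_0^t\big(\|\nabla E\|_2^2+\|n\|_2^2+\|v\|_2^2\big)\,dt'\le C\,(T-t)^{3-2d}.$$

By Theorem 1, the exponent in (b) is attained for every mass and energy. Part (a) is Liu's theorem in the scalar case $d=3$; its other cases are new. We make no claim about stability or about nonsymmetric collapse.

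### Method and credit

The strategy for Theorem 1 comes from Chen and Lin's construction of collapsing white dwarfs [2]. They match a thin layer to the bulk solution to high order at fixed mass. They then solve away from the singularity, using an energy that grows by at most a fixed power of the scale. The accuracy of the expansion beats this growth, so stability is not needed. Earlier forms of this scheme appear in [13, 10], and it is also used in [11, 21].

Here the layer carries all the mass, and we match it to sound waves on both sides (§§2–4). The linearized equation has frequencies $\lambda^{-1}$ and $\lambda^{-2}$, both much larger than the admissible growth rate $(T-t)^{-1}$. We remove them with a comoving energy and the two exact symmetries of the problem (§5).

The picture of a converging spherical soliton goes back to Degtyarev, Zakharov and Rudakov [4], and we claim no priority for the leading-order formal law. For the nonlinear Schrödinger equation, collapsing rings were constructed in [8, 15], and [15] shows that they saturate a universal upper bound. Theorem 2 uses Liu's shrinking-radius argument [12] with a modified virial functional.

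### Notation and standard facts

Put $k=d-1\ge2$ and $c=1/\sqrt5$. Fix a smooth nonincreasing $\psi$ with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. We have
$$\Delta\big(r^{-k/2}\phi(r)\mathbf e\big)=r^{-k/2}(\phi''-\gamma r^{-2}\phi)\mathbf e,$$
where $\gamma=k(k-2)/4$ in the scalar case and $\gamma=k(k+2)/4$ in the vector case. In both cases $\gamma\ge0$.

Let $Q=\operatorname{sech}y$. Then $Q''-Q+2Q^3=0$, $\int Q^2=2$, $\int Q'^2=\frac23$ and $\int Q^4=\frac43$. The operators
$$L_+=-\partial_y^2+1-6Q^2,\qquad L_-=-\partial_y^2+1-2Q^2$$
have kernels $\mathbb RQ'$ and $\mathbb RQ$. Each is bijective on the Schwartz functions orthogonal to its kernel, and $L_+(Q+yQ')=-2Q$. By [19], for some $C$,
$$\|h\|_{H^1}^2\lesssim\langle L_-h,h\rangle+\langle h,Q\rangle^2,\qquad \|f\|_{H^1}^2\lesssim\langle L_+f,f\rangle+C\langle f,Q\rangle^2\quad\text{if }f\perp Q'.\tag{1.2}$$

Let $\mathcal H^s=H^{s+1}\times H^s\times H^s$, and fix an integer $s_0>d/2+4$. Data in $H^\infty$ have a unique local smooth solution, which continues while its $\mathcal H^{s_0}$ norm stays bounded (see [18, 5]). Uniqueness preserves symmetry.

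For completeness, the local theory follows in both cases by contraction in the norm $\sup_t(\|(E,n,v)\|_{\mathcal H^s}+\|E_t\|_{H^{s-1}})$, $s\ge s_0$. One estimates $E_t$ from the differentiated equation, and then $E$ from $\Delta E=-iE_t+(nE)(0)+\int_0^t(nE)_t$. The product estimates are linear in the highest norm, which gives persistence of regularity.

The map $(E,n,v)(t)\mapsto(\bar E,n,-v)(T-t)$ preserves (Z). In §§2–6 we therefore put the singularity at $t=0$ and work with small $t>0$.

## 2. Sound waves with a prescribed jump

For radial $W=(n,v)^{\mathsf T}$, set $\mathcal AW=(n_t+v_r+kv/r,\ v_t+n_r)^{\mathsf T}$. Smoothness of $W$ means smoothness of $n$ and $v\,x/r$ in $(t,x)$.

An *inner wave of degree $p$* is a solution of $\mathcal AW=0$ which is a polynomial in $\log t$ whose coefficients are homogeneous of degree $p$ and smooth on $\{|x|<t\}$. An *outer wave* is defined in the same way, with $\log r$ and the region $\{x\ne0,\ t\ge0\}$. In particular, outer waves are smooth across the sound cone $r=t$.

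**Lemma 3.** *For every $p\in\mathbb Z$ and every $\mathbb R^2$-valued polynomial $\Pi$, there are an inner wave $W^-$ and an outer wave $W^+$ of degree $p$, depending linearly on $\Pi$, with*
$$(W^+-W^-)(t,ct)=t^p\,\Pi(\log t).$$
*If $p=-d$ and $\Pi$ is constant, they contain no logarithms.*

*Proof.* For $s\in\mathbb C$ define
$$\Phi_s^-=\int_{\mathbb S^{d-1}}(t+x\cdot\xi)^s\,d\xi,\qquad \Phi^+_s=r^s\,\mathbf F\Big(-s,\,1-k-s;\,1-\frac k2-s;\,\frac{r-t}{2r}\Big).$$
The regularized hypergeometric function $\mathbf F$ is entire in its three parameters and analytic in its argument off $[1,\infty)$ [16, §15.2]. For $r^sh(z)$ with $z=(r-t)/2r$, the wave equation reads
$$z(1-z)h''+(1-s-\tfrac k2)(1-2z)h'-s(s+k-1)h=0.$$
This is the hypergeometric equation with the parameters above. So both $\Phi_s^\pm$ solve the wave equation. The fields $W_s^\pm=(-\partial_t\Phi^\pm_s,\partial_r\Phi^\pm_s)^{\mathsf T}$ solve $\mathcal AW=0$, have degree $s-1$, and are entire in $s$.

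Let $\mathsf C(s)$ be the matrix with columns $W_s^+(1,c)$ and $-W_s^-(1,c)$. Suppose $\mathsf C(-k)$ is singular. Then a nontrivial combination $\Phi$ of $\Phi^\pm_{-k}$ has zero gradient at $(1,c)$, and it vanishes there by Euler's identity. The function $\Phi(1,\cdot)$ solves a second-order ODE that is regular on $(0,1)$, so it vanishes on $(0,1)$.

As $r\uparrow1$, however, $\Phi^+_{-k}(1,r)\to1/\Gamma(1+k/2)\ne0$, while $\Phi^-_{-k}(1,r)\to\infty$ by Fatou's lemma. This is a contradiction. Hence $\mathsf C^{-1}$ is meromorphic on $\mathbb C$ and holomorphic at $s=-k$.

For $\Pi(L)=L^j\mathbf b/j!$, put
$$(a^+,a^-)^{\mathsf T}=(s-p-1)^{-j-1}\mathsf C(s)^{-1}\mathbf b,\qquad W^\pm=\operatorname*{Res}_{s=p+1}a^\pm(s)W_s^\pm .$$
These are real waves of degree $p$. Their jump is $\operatorname{Res}_{s=p+1}(s-p-1)^{-j-1}t^{s-1}\mathbf b=t^p\Pi(\log t)$. For $p=-d$ and $j=0$ the pole is simple, so no logarithm appears. ∎

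## 3. The formal solution

### 3.1 Ansatz

A *series* is a formal sum $\sum_{p\ge p_0}t^p\,\Pi_p(\log t)$ over integers $p$. Each $\Pi_p$ is a polynomial whose coefficients are numbers or functions of $y$. We write $O_p$ for a series that starts at $t^p$ or later.

For $R=ct+O_2$, define
$$a^2=\frac{M}{2|\mathbb S^{d-1}|},\qquad g=1-\dot R^2,\qquad \lambda=\frac{2gR^k}{a^2},\qquad \eta=\frac\lambda R,\qquad y=\frac{r-R}\lambda .$$
Then $\eta=O_{k-1}$ has positive order. This is where $d\ge3$ is used. Series of waves are evaluated at $r=R$ or $r=R+\lambda y$ by Taylor expansion about $r=ct$.

Apply Lemma 3 term by term to a series, and take the jump of the resulting waves at $r=R$ instead of $r=ct$. This defines an operator $\mathcal K_R$ on series. It is the identity plus an operator that raises the order, so it has an order-preserving inverse. Thus each $\mathbb R^2$-valued $J=O_{k-1}$ determines series of waves $W^\pm$, of degrees $\ge-d$, with
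$$\lambda^2(W^+-W^-)(t,R)=J.$$

Fix a smooth $\chi(y)$ equal to $0$ for $y\le-1$ and to $1$ for $y\ge1$. Our ansatz is
$$E=a\lambda^{-1/2}r^{-k/2}e^{i\theta}P(t,y)\,\mathbf e,\qquad (n,v)^{\mathsf T}=\lambda^{-2}S(t,y)+\chi W^++(1-\chi)W^-,\tag{3.1}$$
where
$$P=Q+f+ih,\qquad \rho=(1+\eta y)^{-k}|P|^2,\qquad S=-2\rho\,(1,\dot R)^{\mathsf T}+\Sigma,$$
$$\dot\theta=\omega:=\lambda^{-2}(1+\Omega)-W_1^-(t,R).$$
The series $f,h,\Sigma$ have real Schwartz coefficients, and $\Omega$ is a real scalar series. Note that $|E|^2=2g\lambda^{-2}\rho$. Put
$$D^\pm=\lambda^2\big(W^\pm(t,R+\lambda y)-W^\pm(t,R)\big),\quad \mathcal T=\lambda\partial_t-\dot\lambda(2+y\partial_y),\quad \mathsf A=\begin{pmatrix}-\dot R&1\\1&-\dot R\end{pmatrix}.$$

The Schrödinger equation becomes $\mathcal S=0$, where
$$\begin{aligned}\mathcal S={}&P_{yy}-\Big[1+\Omega+S_1+\chi J_1+\chi D_1^++(1-\chi)D_1^-+\frac{\gamma\eta^2}{(1+\eta y)^2}\Big]P\\&+i\lambda\big[\lambda P_t-\tfrac12\dot\lambda P-(\dot R+\dot\lambda y)P_y\big].\end{aligned}\tag{3.2}$$
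Since $\mathsf A(1,\dot R)^{\mathsf T}=(0,g)^{\mathsf T}$, the acoustic equations, multiplied by $\lambda^3$, become
$$\mathsf A\Sigma_y+\chi'(\mathsf A-\dot\lambda y)(J+D^+-D^-)+\mathcal TS+\frac{k\eta}{1+\eta y}(S_2,0)^{\mathsf T}=0.\tag{3.3}$$

### 3.2 Solving for a given trajectory

We first solve (3.3) together with
$$\mathcal S=\mu_1Q'+i\mu_2Q,\qquad \int|P|^2dy=2,\qquad \langle f,Q'\rangle=\langle h,Q\rangle=0.\tag{3.4}$$
The unknown is $X=(f,h,\Sigma,J,\Omega,\mu_1,\mu_2)=O_{k-1}$, where $\mu_1,\mu_2$ are real scalar series.

Say that an expression in $(R,X)$ has *weight $p$* if it is always $O_p$ and if, for every $j\ge0$, it changes by $O_{p+j}$ when $R$ changes by $O_{1+j}$ and $X$ changes by $O_{k-1+j}$. Weights add under multiplication, and $\partial_t$ lowers them by one.

Thus $R^{\pm1}$ has weight $\pm1$, and $\dot R$, $g^{\pm1}$, $\mathsf A^{\pm1}$ have weight $0$. Also $\lambda^{\pm1}$ has weight $\pm k$, and $\eta$, $\dot\lambda$, $X$ have weight $k-1$.

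If $R-\tilde R=O_{1+j}$, then $\mathcal K_R-\mathcal K_{\tilde R}$ raises the order by $j$, and hence so does $\mathcal K_R^{-1}-\mathcal K_{\tilde R}^{-1}$. It follows that $\partial_r^lW^\pm(t,R)$ has weight $-d-l$. So $D^\pm$ has weight $2k-2\ge k$.

Write $\mathcal N$ for any expression of weight $k$ with Schwartz or scalar coefficients. Equations (3.3) and (3.4) take the form
$$\begin{aligned}\Sigma_y+\chi'J&=G+\mathcal N,\\ L_+f+(\Omega+\Sigma_1+\chi J_1)Q+\mu_1Q'&=-2k\eta yQ^3+\mathcal N,\\ L_-h+\mu_2Q&=\mathcal N,\\ \langle f,Q\rangle=\mathcal N,\qquad\langle f,Q'\rangle&=\langle h,Q\rangle=0,\end{aligned}\tag{3.5}$$
where
$$G=2\mathsf A^{-1}\Big[\mathcal T\big(Q^2(1,\dot R)^{\mathsf T}\big)+k\eta\dot RQ^2(1,0)^{\mathsf T}\Big].$$
The term $G$ depends only on $R$ and has weight $k-1$.

The left side of (3.5) is a fixed linear map acting on each coefficient of $X$. It is invertible, as follows.

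1. Integrating the first line over $\mathbb R$ gives $J$. Integrating it from $-\infty$ then gives a Schwartz function $\Sigma$.
2. Pairing the second line with $Q'$ and the third with $Q$ gives $\mu_1$ and $\mu_2$.
3. Inverting $L_\pm$ gives $h$, and gives $f$ up to the term $\frac12\Omega(Q+yQ')$.
4. Since $\langle Q+yQ',Q\rangle=1$, the value of $\langle f,Q\rangle$ determines $\Omega$.

For fixed $R$, iteration of (3.5) from $X=0$ gains one order at each step. It therefore converges term by term to a solution $X(R)$. By induction each iterate has weight $k-1$ as a function of $R$, and hence so does $X(R)$.

The $t^{k-1}$ terms of $G$ and $\eta$ contain no logarithm. The same is then true of $X(R)$ and, by Lemma 3, of the degree $-d$ terms of $W^\pm$.

### 3.3 The equation of motion

Pair the second line of (3.5) with $Q'$, integrate by parts, and use the first line. This gives
$$\tfrac23\mu_1=\tfrac12\int G_1Q^2+\tfrac12k\eta\int Q^4+\mathcal N .$$
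Here
$$G_1=\frac2g\big[2\dot R\,\mathcal TQ^2+(k\eta\dot R^2+\lambda\ddot R)Q^2\big],\qquad \int Q^2\,\mathcal TQ^2=-\frac32\dot\lambda\int Q^4,$$
and $\dot\lambda=k\eta\dot R-2\lambda\dot R\ddot R/g$. Therefore
$$\mu_1=\frac{2\eta}g\Big[\frac{1+5\dot R^2}{1-\dot R^2}\,R\ddot R+\frac k2(1-5\dot R^2)\Big]+\mathcal N.\tag{3.6}$$
This is what selects $c^2=1/5$.

Write $R=ct+\xi$. The bracket in (3.6) equals $\frac{5c}2(t\ddot\xi-2k\dot\xi)$ plus terms at least quadratic in $(\xi/t,\dot\xi,t\ddot\xi)=O_1$. Also $g\mathcal N/\eta$ has weight $1$. So the condition $\mu_1=0$ reads
$$t\ddot\xi-2k\dot\xi=\mathcal Q(\xi),$$
where $\mathcal Q(\xi)=O_1$, and $\xi-\tilde\xi=O_p$ implies $\mathcal Q(\xi)-\mathcal Q(\tilde\xi)=O_p$.

With $L=\log t$, the left side maps $t^{p+1}\Pi(L)$ to $t^p(p+1+\partial_L)(p-2k+\partial_L)\Pi$. This operator is onto on polynomials. So the left side has a right inverse $\mathcal I$ that raises the order by one. For each $\beta\in\mathbb R$, iteration solves
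$$\xi=\beta t^{2k+1}+\mathcal I\mathcal Q(\xi),\qquad \xi=O_2.$$
We obtain trajectories $R^\beta$ with $\mu_1=0$ and
$$R^\beta-R^0=\beta t^{2k+1}+O_{2k+2}.\tag{3.7}$$

Finally, (3.2) gives $\operatorname{Im}\int\bar P\mathcal S\,dy=\frac12\lambda^2\frac d{dt}\int|P|^2dy=0$. By (3.4) the same quantity equals $\mu_2(2+O_1)$. Hence $\mu_2=0$, and (3.1) solves (Z) to all orders.

## 4. The approximate solution

### 4.1 Summation

We use Borel's construction. Given a series with coefficients in a Fréchet space, multiply its $p$-th term by $\psi(t/\tau_p)$, where $\tau_p\le\frac12$ tends to zero fast enough. The sum is smooth for $t>0$. It has the given series as an asymptotic expansion, which may be differentiated term by term.

Apply this to $R,f,h,\Sigma,\Omega$. Apply it to $W^-$ as a series in $t$ whose coefficients are smooth functions of $x/t$, $|x/t|\le\frac34$. Apply it to $W^+$ as a series in $r$ whose coefficients are smooth functions of $t/r\in[0,4]$; thus $W^+=0$ for $r\ge1$. Define all other quantities by the formulas of §3.1, with $\theta$ any primitive of $\omega$.

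Let $\zeta=\zeta(r/t)\in[0,1]$ be smooth, supported in $\frac14<r/t<\frac34$, and equal to $1$ for $\frac13\le r/t\le\frac23$. Set
$$U=a\lambda^{-1/2}r^{-k/2}e^{i\theta}\zeta P\,\mathbf e,\qquad \tilde W=\lambda^{-2}\zeta S+\chi W^++(1-\chi)W^-.$$

The residual of $(U,\tilde W)$ in (Z) has three sources.

- *The expressions (3.2) and (3.3) on $\operatorname{supp}\zeta$.* Every term has a Schwartz factor in $y$. Since $|r-ct|/t\lesssim t^{1/2}\langle y\rangle$, this factor absorbs the powers of $y$ in the Taylor remainders of the other factors. The formal expansions vanish, so both expressions are $O(t^\infty)$.
- *The cutoff $\zeta$.* Where $\zeta\ne1$ we have $|y|\gtrsim t^{1-k}$, so Schwartz terms are $O(t^\infty)$.
- *The summed waves.* We have $\mathcal AW^-=O(t^\infty)$ and $\mathcal AW^+=O(r^\infty)$.

These bounds also hold for all derivatives, since each derivative costs a fixed power. In particular, the acoustic residual $\Theta$ is supported in $r\le1$. It extends smoothly to $t=0$ and vanishes to infinite order at $(t,x)=(0,0)$.

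Let $W^c$ solve $\mathcal AW^c=-\Theta$, with any symmetric data in $C_c^\infty(\mathbb R^d\setminus\{0\})$ at $t=0$. It is smooth up to $t=0$ and compactly supported in $x$. By the equation and induction on the number of time derivatives, it vanishes to infinite order at $(0,0)$. So it is $O(t^\infty)$ on $\operatorname{supp}U$.

Put $(N,V)^{\mathsf T}=\tilde W+W^c$ and $\Psi=(U,N,V)$. On some interval $(0,t_1]$, the triple $\Psi$ solves the two acoustic equations exactly, and
$$U_t=i(\Delta U-NU)+\Xi,\qquad \|\partial_t^j\Xi\|_{H^s}=O(t^\infty)\quad\text{for all }j,s.\tag{4.1}$$
All Sobolev norms of $\Psi$ and its time derivatives are bounded by negative powers of $t$. Also $\|U\|_2^2\to M$ as $t\to0$.

### 4.2 Bounds

Let $\epsilon=\lambda/t\simeq t^{k-1}$ and $W^o=\chi W^++(1-\chi)W^-+W^c$. The first corrections contain no logarithms, so
$$\begin{gathered}P=Q+O(\epsilon),\qquad S=-2Q^2(1,\dot R)^{\mathsf T}+O(\epsilon),\qquad \lambda^2\omega=1+O(\epsilon),\\ |W^o|\lesssim(t+r)^{-d},\qquad |\partial_{t,r}W^\pm|+|\partial_{t,r}W^c|\lesssim(t+r)^{-d-1}.\end{gathered}\tag{4.2}$$
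The error bounds in the first line persist under $t\partial_t$ and $\partial_y$. Those for $P$ and $S$ hold on $\operatorname{supp}\zeta$ with rapid decay in $y$. Since $t^{-d}\simeq\epsilon\lambda^{-2}$, we obtain, uniformly in $x$,
$$\lambda U=e^{i\theta}\big(\sqrt{2g}\,Q+O(\epsilon)\big)\mathbf e,\qquad \lambda^2N=-2Q^2+O(\epsilon).\tag{4.3}$$

### 4.3 Prescribing the energy

By (4.1), $\frac d{dt}\mathcal E(\Psi)=O(t^\infty)$. So $\mathcal E_*=\lim_{t\to0}\mathcal E(\Psi(t))$ exists.

**Lemma 4.** *The number $\beta$ and the data for $W^c$ can be chosen so that $\mathcal E_*=\mathcal E_0$.*

*Proof.* Fix one construction with $\beta=0$, and compare it with an arbitrary one. Write $W_*=(W^++W^c)|_{t=0}$.

The quantity $\mathcal E(\Psi)-\frac12\|W^o\|_2^2$ is a sum of integrals with Schwartz integrands in $y$. Up to a term of weight $-k-1$, its expansion is
$$\frac M{3\lambda^2}\Big(1-4+\frac{2(1+\dot R^2)}g\Big)=\frac{M(5\dot R^2-1)}{3g\lambda^2}.$$
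By (3.7), the terms of weight $-k-1$ in the two constructions differ by $O_{k-1}$. The displayed terms differ by $C_*\beta+O_1$, where $C_*>0$ depends only on $d$ and $M$.

Now consider $\frac12\|W^o\|_2^2$. The two series $W^\pm$ differ only in degrees $\ge k-1\ge1$. Hence the functions $W^\pm$, and also $W^c$, differ by $O((t+r)^{1/2})$. The two cutoffs $\chi(y)$ differ by $O(t^{k+1})$ on a set of volume $O(t^{2k})$, which contributes $O(t^{3k+1-2d})=o(1)$. Dominated convergence, with majorant $r^{1/2-d}$ on a ball, gives
$$\mathcal E_*^\beta-\mathcal E_*^0=C_*\beta+\tfrac12\int\big(|W_*^\beta|^2-|W_*^0|^2\big)dx.$$

Choose $\beta$ with $\mathcal E_*^0+C_*\beta<\mathcal E_0$. By changing the data for $W^c$, we may replace $W_*^\beta$ by $W_*^0+\psi(r/r_0)(W_*^\beta-W_*^0)$. For small $r_0$ the integral is small, so $\mathcal E_*^\beta<\mathcal E_0$. Finally, add to the data a bump supported away from both $W_*^0$ and $W_*^\beta$. This raises the integral by any prescribed amount. ∎

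We fix this $\Psi$. All constants in §§5–6 may depend on it.

## 5. The linearized flow grows at most polynomially

For symmetric $u=(w,m,z)$, put $q=2\operatorname{Re}(\bar U\cdot w)$ and
$$\mathcal Lu=\big(i(\Delta w-Nw-mU),\ -\nabla\cdot z,\ -\nabla(m+q)\big),$$
$$\|u\|_t^2=\|\nabla w\|_2^2+\lambda^{-2}\|w\|_2^2+\|m\|_2^2+\|z\|_2^2.$$

**Proposition 5.** *After decreasing $t_1$, there are $C,\Gamma$ with the following property. If $u$ is a smooth symmetric solution of $u_t=\mathcal Lu+F$ on $[t_*,t]\subset(0,t_1]$ and $u(t_*)=0$, then*
$$\|u(t)\|_t\le Ct^{-4k}\int_{t_*}^t(t/s)^\Gamma\|F(s)\|_s\,ds.$$

*Proof.* In this proof we normalize $dx$ to be $r^kdr$.

**Step 1: a comoving energy.** Let $b=\dot R\zeta$ and $B=b\,x/r$. Define
$$\mathcal F(u)=\int|\nabla w|^2+(N+\omega)|w|^2+mq+\tfrac12m^2+\tfrac12|z|^2-B\cdot\big(\operatorname{Im}(\bar w\cdot\nabla w)+mz\big).$$
Write $\mathcal F(\cdot,\cdot)$ for the associated real symmetric bilinear form. Put $U^\sharp=U_t+B\cdot\nabla U-i\omega U$. Integration by parts, using that $z$ is curl-free, gives
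$$\begin{aligned}(\partial_t\mathcal F)(u)+2\mathcal F(u,\mathcal Lu)=\int\ &(\dot\omega+N_t+B\cdot\nabla N)|w|^2+2m\operatorname{Re}(\overline{U^\sharp}\cdot w)\\&-B_t\cdot\big(\operatorname{Im}(\bar w\cdot\nabla w)+mz\big)-\partial_iB_j\big(2\operatorname{Re}(\partial_i\bar w\cdot\partial_jw)+z_iz_j\big)\\&+\tfrac12(\Delta\operatorname{div}B)|w|^2-\tfrac12(\operatorname{div}B)(mq+m^2-|z|^2).\end{aligned}$$
The terms $\pm\int mB\cdot\nabla q$, which come from the two momenta, have cancelled.

Derivatives of $B$ of order $j$ are $O(t^{-j})$. Also $(\partial_t+\dot R\partial_r)y=-\dot\lambda y/\lambda=O(|y|/t)$. Hence (4.2) gives
$$|\dot\omega|+|N_t+B\cdot\nabla N|\lesssim t^{-1}\lambda^{-2},\qquad \lambda\|U^\sharp\|_\infty+\|U^\sharp\|_2\lesssim t^{-1}.$$
Since $\|U\|_\infty\lesssim\lambda^{-1}$, we conclude that
$$|(\partial_t\mathcal F)(u)+2\mathcal F(u,\mathcal Lu)|\lesssim t^{-1}\|u\|_t^2.\tag{5.1}$$

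**Step 2: coercivity.** Define functions of $y$, extended by zero where $r<0$, by
$$w=e^{i\theta}r^{-k/2}\lambda^{1/2}\hat w\,\mathbf e,\qquad \hat w=w_1+iw_2,\qquad (m,z)=r^{-k/2}\lambda^{-1/2}\big(\hat m,\ \hat z\,x/r\big).$$
Then
$$\|u\|_t^2=\int|\hat w'|^2+(1+\gamma\lambda^2r^{-2})|\hat w|^2+\hat m^2+\hat z^2\,dy.$$
Put $\kappa=\sqrt{8/g}$. Use (4.2), (4.3) and $|\int B\cdot\operatorname{Im}(\bar w\cdot\nabla w)|\le\lambda\|u\|_t^2$, and complete the squares. This gives $\mathcal F(u)=\mathcal F_0(u)+O(\epsilon)\|u\|_t^2$, where
$$\begin{aligned}\mathcal F_0(u)={}&\langle L_+w_1,w_1\rangle+\langle L_-w_2,w_2\rangle\\&+\int\frac{\gamma\lambda^2}{r^2}|\hat w|^2+\frac g2(\hat m+\kappa Qw_1)^2+\frac12(\hat z-b\hat m)^2+\frac12(\dot R^2-b^2)\hat m^2\,dy.\end{aligned}$$
Each term in the second line is nonnegative. This is essentially the form that governs the stability of one-dimensional Zakharov solitons [20, 17].

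Fix $\varphi\in C_c^\infty(\mathbb R)$ with $\int\varphi QQ'=1$. Define real functionals
$$\ell_0(u)+i\ell_1(u)=\lambda^{-1}\int\bar U\cdot w\,dx=a\int Q\hat w\,dy+O(\epsilon)\|u\|_t,\qquad \ell_2(u)=\int\varphi\hat m\,dy.$$
Write $w_1=w_\perp+\sigma Q'$ with $w_\perp\perp Q'$. Then (1.2) controls $w_\perp$ and $w_2$, and
$$\kappa\sigma=\int\varphi(\hat m+\kappa Qw_1)-\kappa\int\varphi Qw_\perp-\ell_2(u)$$
controls $\sigma$. The squares in $\mathcal F_0$ then control $\hat m$ and $\hat z$. So for a large constant $C_0$ and small $t$,
$$\mathcal F(u)+C_0\ell_0(u)^2\simeq\|u\|_t^2\qquad\text{if }\ell_1(u)=\ell_2(u)=0.\tag{5.2}$$

**Step 3: the symmetry directions.** Let $Z_1=(iU,0,0)$ and $Z_2=\Psi_t-\omega Z_1$. We claim that
$$|\mathcal F(Z_1,u)|\lesssim\frac\lambda t\|u\|_t,\qquad |\mathcal F(Z_2,u)|\lesssim\frac1{t\lambda}\|u\|_t.\tag{5.3}$$

First, $\mathcal F(Z_1,u)=\operatorname{Re}\int\overline{i\mathcal G}\cdot w$, where by (4.1)
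$$\mathcal G=(-\Delta+N+\omega)U+iB\cdot\nabla U+\tfrac i2(\operatorname{div}B)U=i\big(U^\sharp+\tfrac12(\operatorname{div}B)U-\Xi\big).$$
Since $\|\mathcal G\|_2\lesssim t^{-1}$ and $\|w\|_2\le\lambda\|u\|_t$, the first bound follows.

Next, let $K$ be the triple with $(\hat w,\hat m,\hat z)=\zeta\,(Q',-\kappa QQ',-\dot R\kappa QQ')$. By (4.2), $\|\partial_tW^o\|_2\lesssim t^{-d}\simeq\epsilon\lambda^{-2}$. Differentiating the layer terms of $\Psi$ therefore gives
$$Z_2=-a\dot R\lambda^{-2}\big(K+O(\epsilon)\big)\quad\text{in the norm }\|\cdot\|_t.\tag{5.4}$$
For $K$, the function $\hat m+\kappa Qw_1$ vanishes. The functions $L_+w_1$, $\hat z-b\hat m$ and $(\dot R^2-b^2)\hat m$ are $O(t^\infty)$, and $\lambda^2r^{-2}\lesssim\epsilon^2$ on its support. Hence $|\mathcal F_0(K,u)|\lesssim\epsilon\|u\|_t$, which proves the second bound.

We also record that $\ell_1(Z_1)\simeq\lambda^{-1}$, $\ell_2(Z_1)=0$ and, by (5.4), $\ell_2(Z_2)\simeq\lambda^{-2}$.

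**Step 4: modulation.** By these last relations, there is a unique decomposition
$$u=\tilde u+\alpha_1Z_1+\alpha_2\Psi_t,\qquad \ell_1(\tilde u)=\ell_2(\tilde u)=0.$$
By phase and time-translation invariance, $(\partial_t-\mathcal L)Z_1=(i\Xi,0,0)$ and $(\partial_t-\mathcal L)\Psi_t=(\Xi_t,0,0)$. So
$$\tilde u_t=\mathcal L\tilde u-p_1Z_1-p_2Z_2+\tilde F,$$
where $p_1=\dot\alpha_1+\omega\dot\alpha_2$, $p_2=\dot\alpha_2$ and $\tilde F=F-(i\alpha_1\Xi+\alpha_2\Xi_t,0,0)$.

The functional $\ell_2$ pairs $\tilde m$ with $r^{-k/2}\lambda^{-1/2}\varphi(y)$. The first derivatives of this function in $t$ and $x$ are $O(\lambda^{-1})$ in $L^2$. Differentiating $\ell_2(\tilde u)=0$ thus gives
$$|p_2|\lesssim\lambda\|\tilde u\|_t+\lambda^2\|\tilde F\|_t.\tag{5.5}$$

Next,
$$\frac d{dt}\int\bar U\cdot\tilde w=\int\bar\Xi\cdot\tilde w-i\int\tilde m|U|^2-ip_1\|U\|_2^2-p_2\int\bar U\cdot(U_t-i\omega U)+\int\bar U\cdot\tilde F_1 .$$
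The integral multiplying $p_2$ is $O(\lambda^{-1})$, and its real part is $\operatorname{Re}\int\bar U\cdot\Xi=O(t^\infty)$. Also $\||U|^2\|_2\lesssim\lambda^{-1}$. Taking imaginary and real parts gives
$$|p_1|\lesssim\lambda^{-1}\|\tilde u\|_t+\lambda\|\tilde F\|_t,\qquad \Big|\frac d{dt}\ell_0(\tilde u)\Big|\lesssim t^{-1}\|\tilde u\|_t+\|\tilde F\|_t.\tag{5.6}$$

The powers of $\lambda$ in (5.3) cancel those in (5.5) and (5.6):
$$|p_1\mathcal F(Z_1,\tilde u)|+|p_2\mathcal F(Z_2,\tilde u)|\lesssim t^{-1}\|\tilde u\|_t^2+\|\tilde u\|_t\|\tilde F\|_t .$$
Moreover $\lambda(|\dot\alpha_1|+|\dot\alpha_2|)\lesssim\|\tilde u\|_t+\|\tilde F\|_t$. Set
$$\mathcal Y=\mathcal F(\tilde u)+C_0\ell_0(\tilde u)^2+\lambda^2(\alpha_1^2+\alpha_2^2).$$
Then $\|\tilde F\|_t\le\|F\|_t+C\mathcal Y^{1/2}$. Together with (5.1) and (5.2), these bounds give
$$\dot{\mathcal Y}\le2\Gamma t^{-1}\mathcal Y+C\mathcal Y^{1/2}\|F\|_t,\qquad\mathcal Y(t_*)=0.$$
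Finally, $\|Z_1\|_t+\|\Psi_t\|_t\lesssim\lambda^{-3}$, so $\|u\|_t\lesssim\lambda^{-4}\mathcal Y^{1/2}$. Integration proves the proposition. ∎

## 6. Proof of Theorem 1

Let $\tau_j\downarrow0$. Let $\Psi+u_j$ be the smooth solution of (Z) with $u_j(\tau_j)=0$. Let $I_j\subset[\tau_j,t_1]$ be the largest interval starting at $\tau_j$ on which it exists and
$$\|u_j(t)\|_{\mathcal H^{s_0}}\le t^{4k}.\tag{6.1}$$
Call a quantity *flat* if, for every $p$, it is bounded by $C_pt^p$ on $I_j$ with $C_p$ independent of $j$. We drop the index and write $u_j=(w,m,z)$.

**The energy norm.** We have $u_t=\mathcal Lu+F$ with $F=(-\Xi-imw,\,0,\,-\nabla|w|^2)$. By (6.1) and Sobolev embedding,
$$\|F\|_t\le C_pt^p+C\big(\|m\|_{W^{1,\infty}}+\|w\|_\infty\big)\|u\|_t\le C_pt^p+Ct^{4k}\|u\|_t.$$
For $p>\Gamma$, Proposition 5 shows that $\phi(t)=t^{4k-\Gamma}\|u\|_t$ satisfies $\phi(t)\le C_pt^{p-\Gamma}+C\int_{\tau_j}^t\phi$. By Gronwall's inequality, $u$ is flat in $\mathcal H^0$. By interpolation with (6.1), it is flat in $\mathcal H^{s_0-1}$.

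**Gaining a derivative.** Suppose $u$ is flat in $\mathcal H^s$ for some integer $s\ge s_0-1$. Then $H^{s-3}$ is an algebra. Multiplication by $\Psi$ or its derivatives preserves flatness. With $n=N+m$,
$$w_t=i(\Delta w-nw-mU)-\Xi,\qquad m_t=-\nabla\cdot z,\qquad z_t=-\nabla(m+q+|w|^2).\tag{6.2}$$
So $w_t$ and $m_t$ are flat in $H^{s-1}$, $m_{tt}$ is flat in $H^{s-2}$, and $w_{tt}$ is flat in $H^{s-3}$. Differentiating twice gives
$$(\partial_t-i\Delta+in)w_{tt}=-i\big(2n_tw_t+n_{tt}w+(mU)_{tt}\big)-\Xi_{tt}.$$
The right side is flat in $H^{s-2}$. For a spatial derivative $\partial^\nu$ with $|\nu|\le s-2$,
$$\|[\partial^\nu,n]w_{tt}\|_2\lesssim\|\nabla n\|_{H^{s-3}}\|w_{tt}\|_{H^{s-3}},$$
which is flat. At $t=\tau_j$ we have $w_{tt}=-i(\Delta-N)\Xi-\Xi_t=O(\tau_j^\infty)$ in every Sobolev space.

Since $n$ is real, the $L^2$ energy estimate shows that $w_{tt}$ is flat in $H^{s-2}$. The time derivative of the first equation in (6.2) then shows that $w_t$ is flat in $H^s$. That equation itself shows that $w$ is flat in $H^{s+2}$. The acoustic energy estimate now shows that $(m,z)$ is flat in $H^{s+1}$.

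By induction, $u$ is flat in every $\mathcal H^s$. By (6.2), so are all its time derivatives.

**The limit.** In particular, $\|u_j\|_{\mathcal H^{s_0}}\le Ct^{4k+1}$ on $I_j$. Choose $T\le t_1$ with $CT\le\frac12$. Then (6.1) is strictly improved for $t\le T$. By the continuation criterion, $[\tau_j,T]\subset I_j$ for all large $j$.

By Arzelà–Ascoli, a subsequence of $u_j$ converges in $C^\infty_{\rm loc}((0,T]\times\mathbb R^d)$. By Fatou's lemma, the limit $u$ and all its time derivatives are $O(t^\infty)$ in every Sobolev space. Thus $\Psi+u$ is a smooth symmetric solution on $(0,T]$.

Its conserved mass and energy equal their limits as $t\to0$. These are $M$ and, by Lemma 4, $\mathcal E_0$. The uniform asymptotics follow from (4.3) and $g\to\frac45$. By (4.2),
$$\|\nabla U\|_2^2\sim|\mathbb S^{d-1}|\,a^2\lambda^{-2}\int Q'^2=\frac{M}{3\lambda^2}.$$
Since $U$ is supported in $r\le t$, the whole mass concentrates at the origin. Reversing time completes the proof. ∎

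## 7. Proof of Theorem 2

We return to the original direction of time. Let $\mathcal D=\|\nabla E\|_2^2+\|n\|_2^2+\|v\|_2^2$. For $A>0$, put
$$\psi_0=\psi(r/A),\qquad\psi_1=\psi(r/2A),\qquad B=\psi_0x,\qquad \Phi(r)=\int_r^\infty\psi_1v\,dr'.$$
For a small $\vartheta=\vartheta(d)>0$, define
$$Y_A=-\int B\cdot\big(\operatorname{Im}(\bar E\cdot\nabla E)+nv\big)+\vartheta\int n\Phi.$$
The first integral is Merle's localized virial [14]. The second is a localized form of a nonlocal term in the virial identity of [7]. It will control $n$ near the origin in every dimension.

Hardy's inequality $\|\Phi\|_2\le\frac2d\|r\Phi_r\|_2$, applied to $\Phi$ and to $\partial_A\Phi$, gives
$$A^{-1}|Y_A|+|\partial_AY_A|\le C_1(\mathcal D+M).\tag{7.1}$$

**The virial inequality.** Integration by parts gives
$$\begin{aligned}\frac d{dt}\int B\cdot\big(\operatorname{Im}(\bar E\cdot\nabla E)+nv\big)=\int\ &\partial_iB_j\big(2\operatorname{Re}(\partial_i\bar E\cdot\partial_jE)+v_iv_j\big)-\tfrac12(\Delta\operatorname{div}B)|E|^2\\&+(\operatorname{div}B)\big(n|E|^2+\tfrac12n^2-\tfrac12|v|^2\big),\end{aligned}$$
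and
$$\frac d{dt}\int n\Phi=\int\psi_1\big(n^2+n|E|^2-|v|^2\big)+nI,\qquad I(r)=\int_r^\infty(\partial_r\psi_1)(n+|E|^2)\,dr'.$$
The function $I$ is supported in $r\le4A$. By Cauchy–Schwarz, $\|I\|_2\le C\|n+|E|^2\|_{L^2(r\ge2A)}$.

The symmetric matrix $(\partial_iB_j)$ is at most the identity. For symmetric $v$,
$$\tfrac12(\operatorname{div}B)|v|^2-\partial_iB_jv_iv_j=\tfrac12\big((d-2)\psi_0-r\partial_r\psi_0\big)|v|^2\ge0.$$
Put $\varsigma=d-\operatorname{div}B-\vartheta(1-\psi_1)$. It follows that
$$\begin{aligned}\partial_tY_A+(d-\vartheta)\mathcal E\ge{}&(d-2-\vartheta)\|\nabla E\|_2^2+\tfrac{d-3\vartheta}2\|v\|_2^2-CMA^{-2}\\&+\int\varsigma\big(n|E|^2+\tfrac12n^2\big)+\tfrac\vartheta2\psi_1n^2+\vartheta nI.\end{aligned}$$

Here $0\le\varsigma\le C$. Also $\varsigma=0$ for $r\le A$, $\varsigma\ge2$ for $r\ge2A$, and $\psi_1=1$ for $r\le2A$. Use
$$n|E|^2+\tfrac12n^2\ge\tfrac14n^2-|E|^4,\qquad |nI|\le\tfrac14n^2+I^2.$$
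For small $\vartheta$, the last integral is then at least $\frac\vartheta4\|n\|_2^2-C\int_{r\ge A}|E|^4$.

The radial Sobolev inequality $r^k|E|^2\lesssim\|E\|_2\|\nabla E\|_2$ [1, Lemma 1.7.3] bounds the quartic integral by $CM^{3/2}A^{-k}\|\nabla E\|_2$. By Young's inequality, there are $c_0>0$ and $C$, depending only on $d$ and $M$, such that
$$\partial_tY_A\ge2c_0\mathcal D-(d-\vartheta)\mathcal E-C(A^{-2}+A^{-2k}).\tag{7.2}$$

**Shrinking the radius.** We follow [12]. Let $\nu=c_0/((2k+1)C_1)$. For finite $T'\le T$, put $\tau=T'-t$ and $\Upsilon(t)=Y_{\nu\tau}(t)$. By (7.1) and (7.2),
$$\dot\Upsilon\ge c_0\mathcal D+\frac{2k}\tau|\Upsilon|-C(1+\tau^{-2k}),\tag{7.3}$$
with $C$ depending only on $d$, $M$ and $\mathcal E$. Hence $\frac d{dt}(\tau^{2k}\Upsilon)\ge-C(1+\tau^{2k})$.

If $T'<T$, then $\tau^{2k}\Upsilon\to0$ as $t\uparrow T'$, by (7.1). Integrating up to $T'$ gives
$$Y_A(t)\le C(A+A^{1-2k})\qquad\text{whenever }t+A/\nu\le T.\tag{7.4}$$
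The case $t+A/\nu=T$ follows by continuity in $A$.

(a) Suppose $\mathcal E<0$ and $T=\infty$. For a large fixed $A$, (7.2) gives $\partial_tY_A\ge|\mathcal E|$. Then $Y_A(t)\to\infty$, which contradicts (7.4).

(b) Take $T'=T$ and integrate (7.3) over $[0,t]$. Using (7.4),
$$c_0\int_0^t\mathcal D\le\Upsilon(t)-\Upsilon(0)+C\int_0^t\big(1+(T-t')^{-2k}\big)dt'\le C'(T-t)^{1-2k}.$$
Since $1-2k=3-2d$, this is the claim. ∎
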